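\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\doc}{\noindent{\bf Proof. }}
\def\e{\varepsilon}
\def\la{\lambda}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\bP{\mathbf{P}}
\def\bE{\mathbf{E}}
\def\Cl{\mathcal{C}}
\def\Oo{\mathcal{O}}
\def\V{\mathcal{V}}
\def\Nn{\mathcal{N}}
\def\one{1_{\mathcal{C}}}

\begin{document}
\title{Einstein relation and higher-order response for the biased
random walk on a supercritical percolation cluster}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{footnotesize}
On the infinite cluster of supercritical bond percolation in $\Z^d$, $d\ge2$,
we study the random walk with a small bias $\la$. We prove that its velocity
satisfies the Einstein relation and, moreover, coincides with an odd polynomial
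in $\la$ up to a remainder $O(|\la|^{d+1-\delta})$ for every $\delta>0$.
From this we deduce that the speed is strictly increasing for small bias.
The main tool is an ansatz with smoothing whose discrepancy is essentially
a product of two small fluctuations.

\end{footnotesize}

\section{Introduction}

On the lattice $\Z^d$, $d\ge2$, consider Bernoulli bond percolation with
parameter $p\in(p_c,1)$. Put $a_{xy}=1$ if $\{x,y\}$ is an open edge and
$a_{xy}=0$ otherwise. Let $\Cl$ be the infinite open cluster. The walk with bias
$\la\in\R^d$ is the Markov chain $X_n$ on $\Cl$ with transition probabilities
\begin{equation}\label{1.1}
\frac{a_{xy}e^{\la\cdot(y-x)}}{\pi_\la(x)},\qquad
\pi_\la(x)=\sum_y a_{xy}e^{\la\cdot(y-x)} .
\end{equation}
For $\la=0$ the diffusively rescaled walk converges to a Brownian motion with
covariance matrix $\sigma^2I$, $\sigma>0$ (see \cite{SS}, \cite{BB}, \cite{MP07}).
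For $\la\ne0$, Berger, Gantert and Peres \cite{BGP} (in the plane) and
Sznitman \cite{Sz} (for all $d\ge2$ and all directions) proved that the limit
\[
v(\la)=\lim_{n\to\infty}X_n/n
\]
exists almost surely and is deterministic. It is nonzero for small $\la\neq0$.
It vanishes for large $\la$, because the walk is held in the dead ends of the
cluster. The transition between the two regimes is sharp \cite{FH}.

The \textit{Einstein relation} asserts that the mobility equals the diffusivity:
\begin{equation}\label{1.2}
v(\la)=\sigma^2\la+o(|\la|),\qquad \la\to0 .
\end{equation}
Lebowitz and Rost \cite{LR} proved a weak form of this relation, which concerns
times of order $|\la|^{-2}$. In (\ref{1.2}) time tends to infinity first, and this
is much harder to handle. Relations of this type were established for two-valued
positive conductances in $d\ge3$ \cite{KO}, for uniformly elliptic reversible
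diffusions \cite{GMP}, and for Galton--Watson trees \cite{BHOZ}. Closest to our
setting are the paper of Gantert, Guo and Nagel \cite{GGN} on uniformly elliptic
independent conductances, and that of Gantert, Meiners and M\"uller \cite{GMM} on
percolation on a ladder. The first-order response of the environment seen from
the walk is studied in \cite{GGN} (for $d\ge3$) and in \cite{MP18}. We also recall
a recent preprint of Bou-Rabee and Xu with an algebraic rate for uniformly
elliptic diffusions; we were unable to consult it and do not use it.
For the percolation cluster in $\Z^d$, both (\ref{1.2}) and the monotonicity of the
speed for small bias have, to our knowledge, remained open; see the survey
\cite{BF} and the discussion in \cite{GMM}.

Our main goal is to prove (\ref{1.2}) for all $d\ge2$ and $p>p_c$, in the sharper form
\begin{equation}\label{1.3}
v(\la)=\sigma^2\la+\sum_{3\le j\le d,\ j\ {\rm odd}}v_j(\la)+O(|\la|^{d+1-\delta})
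\qquad\forall\delta>0,
\end{equation}
where $v_j$ is a homogeneous polynomial map of degree $j$. We know of no estimate
of this order even for uniformly elliptic media. We then show that (\ref{1.3}) can
be differentiated along rays, which gives the monotonicity. The precise
statements are Theorems \ref{th1}--\ref{th3}.

The method is suggested by the paper of Pastukhova \cite{P} on fourth-order
operators with periodic coefficients. Three devices are combined there.
The homogenized operator is replaced by an $\e$-dependent operator with constant
coefficients, which absorbs the mean values of the higher-order terms.
The correctors act on smoothed functions, as in \cite{ZhP}. Finally, accuracy is
gained by reducing the error to a product of two small quantities. We use
counterparts of all three devices, with $\e$ slightly larger than $|\la|$.
The two small quantities are now random fluctuations of order $\e^{d/2}$, and this
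explains the exponent in (\ref{1.3}). The only result on homogenization of the
cluster needed for the estimates is the local limit theorem of Dario and Gu
\cite{DG} for the \textit{unbiased} walk. Other borrowed ideas are listed in
Section 8.

\section{The statement of the problem}

\textbf{2.1.} The symbols $\PP$ and $\E$ refer to percolation, $\|\cdot\|_q$ is the
norm in $L^q(\PP)$, and $\theta=\PP(0\in\Cl)$. We identify a random variable
$\phi(a)$ with the stationary field $\phi(x)=\phi(\tau_xa)$, where $\tau_x$ is the
shift. By $\bP_\la$ and $\bE_\la$ we denote the joint law of the configuration,
conditioned on $0\in\Cl$, and of the walk (\ref{1.1}) with $X_0=0$. Constants $c,C$
may depend on $d$, $p$, the function $f$ below and the exponents under
consideration. They never depend on $\la$ or on the small parameter $\e$.

\begin{theorem}\label{th1}
Let $d\ge2$ and $p\in(p_c,1)$. There is an odd polynomial map
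$\V:\R^d\to\R^d$ of degree at most $d$, with linear part $\sigma^2\la$, such that
for every $\delta>0$
\begin{equation}\label{2.1}
|v(\la)-\V(\la)|\le C|\la|^{d+1-\delta},\qquad |\la|\le1 .
\end{equation}
\end{theorem}

Thus the error in (\ref{1.2}) is $O(|\la|^{3-\delta})$ for $d=2$ and $O(|\la|^3)$
for $d\ge3$. There is a similar expansion for the environment seen from the walk.

\begin{theorem}\label{th2}
Let $f$ be a real function of finitely many edges. There is a polynomial
$\mathcal F$ of degree at most $d-1$ such that for every $\delta>0$
\[
\limsup_{n\to\infty}\bE_\la\Big|\frac1n\sum_{k<n}f(X_k)-\mathcal F(\la)\Big|
\le C|\la|^{d-\delta},\qquad 0<|\la|\le1 .
\]
\end{theorem}

\begin{theorem}\label{th3}
There is $h_0>0$ such that, for every unit vector $\omega$, the map
$h\mapsto v(h\omega)$ is continuously differentiable on $[0,h_0]$, and both
$\omega\cdot v(h\omega)$ and $|v(h\omega)|$ are strictly increasing there.
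For every $\delta>0$, uniformly in $\omega$,
\begin{equation}\label{2.2}
\partial_h v(h\omega)=\partial_h\V(h\omega)+O(h^{d-1-\delta}),\qquad h\to0 .
\end{equation}
\end{theorem}

\textbf{2.2.} For $x\in\Cl$ we set
\[
Au(x)=\sum_ya_{xy}(u(x)-u(y)),\qquad
Bu(x)=\sum_ya_{xy}(e^{\la\cdot(y-x)}-1)(u(y)-u(x)),
\]
and we put $Au=Bu=0$ outside $\Cl$. The generator of the chain (\ref{1.1}) is
$\pi_\la^{-1}(B-A)$. Given $\zeta\in\R^d$ and $f$, we shall construct a function $U$
and a number $\gamma=\gamma_\e(\la)$ such that on $\Cl$
\begin{equation}\label{2.3}
(B-A)U=\e\pi_\la(\gamma-f)+\e r,\qquad U(x)=\zeta\cdot x+\psi(x).
\end{equation}
Here $\psi$ and $r$ are stationary fields, the discrepancy $r$ is almost of order
$\e^d$, and $\gamma_\e$ is holomorphic in $\la$. Theorem \ref{th1} corresponds to
$|\zeta|=1$, $f=0$, and Theorem \ref{th2} to $\zeta=0$.

Sections 3 and 4 collect what we need about the cluster and about smoothing.
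In Section 5 we construct $U$ and prove Theorems \ref{th1} and \ref{th2}.
One ingredient, Lemma \ref{L5.1} on the influence of traps, is postponed to
Section 6. Theorem \ref{th3} is proved in Section 7, and Section 8 contains remarks.

\section{The cluster and its heat kernel}

\textbf{3.1. Known facts.} Finite clusters are small
\cite[Theorems 8.18 and 8.21]{Gr}:
\begin{equation}\label{3.1}
\PP(0\notin\Cl,\ 0\mbox{ is joined to }x\mbox{ by an open path})\le Ce^{-c|x|}.
\end{equation}
Let $Q_l(z)=z+\{-l,\dots,l\}^d$; diameters are measured in the maximum norm.
We call $Q_l(z)$ \textit{good} if the open graph restricted to it has exactly one
component of diameter at least $l/(8d)$, and this \textit{large component} joins
opposite faces. By \cite{PP} (see also \cite[\S7.4]{Gr}),
\begin{equation}\label{3.2}
\PP(Q_l(z)\mbox{ is not good})\le Ce^{-cl}.
\end{equation}

Let $P_t=\one e^{-tA}$. Its kernel $p_t(x,y)$ is symmetric and vanishes unless
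$x,y\in\Cl$. The corresponding continuous-time walk has a diffusivity
$\bar\sigma^2$. It is a time change of the unbiased chain, so the ergodic theorem gives
\begin{equation}\label{3.3}
\bar\sigma^2=\bar\pi\sigma^2,\qquad \bar\pi=\E(\pi_0(0)\mid0\in\Cl).
\end{equation}
Put $\bar p_t(x)=(2\pi\bar\sigma^2t)^{-d/2}\exp(-|x|^2/(2\bar\sigma^2t))$.
Theorem 1 of \cite{DG} states the following. For every $\kappa>0$ there are $c,C>0$
and random times $\mathcal T_y$ with $\PP(\mathcal T_y\ge t)\le C\exp(-t^c/C)$
such that
\begin{equation}\label{3.4}
|p_t(x,y)-\theta^{-1}\bar p_t(x-y)|\le Ct^{-\frac{d+1}2+\kappa}
\exp\Big(-\frac{|x-y|^2}{Ct}\Big)
\end{equation}
whenever $x,y\in\Cl$ and $t\ge\max(\mathcal T_y,|x-y|)$.

We also use the elementary bound, valid for every configuration,
\begin{equation}\label{3.5}
p_t(x,y)\le C\exp\big(-|x-y|/\sqrt{1+t}\,\big).
\end{equation}
Indeed, for $|\xi|\le1$ the symmetric part of $e^{\xi\cdot x}Ae^{-\xi\cdot x}$ is
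bounded below by $-C|\xi|^2$. Hence $p_t(x,y)\le e^{Ct|\xi|^2-\xi\cdot(x-y)}$, and
one takes $|\xi|=(1+t)^{-1/2}$.

For an edge $e$, the superscripts $+$ and $-$ mean that $e$ is declared open or
closed, and $D_e\phi=\phi^+-\phi^-$. Note that $\|\phi^\pm\|_q\le C\|\phi\|_q$.
In expressions such as $x-e$, the edge stands for one of its ends. If the edges
are revealed one at a time, the martingale difference of $\phi$ at $e$ has norm at
most $\|D_e\phi\|_q$. So the inequalities of Burkholder and Minkowski give
\begin{equation}\label{3.6}
\|\phi-\E\phi\|_q^2\le C\sum_e\|D_e\phi\|_q^2,\qquad 2\le q<\infty .
\end{equation}

\textbf{3.2. Classes of kernels.} Let $\e>0$ be small, and put
\[
T=\e^{-2},\qquad \langle x\rangle=1+\e|x|,\qquad \mu=|\la|/\e .
\]
In Sections 3--5 we assume $\mu\le1$. Unless otherwise stated, $\la$ may be complex.

We write $\phi\prec\alpha$ if $\|\phi\|_q\le C\e^{-\kappa}\alpha$ for all $q<\infty$
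and $\kappa>0$, uniformly in the other variables. A bound containing the weight
$\rho(x)=\langle x\rangle^{-m}$ is meant to hold for every $m$. A quantity is
\textit{negligible} if it is $\prec\e^m$ for every $m$.

Operators are identified with their kernels. A kernel is covariant if
$K(x,y;a)=K(0,y-x;\tau_xa)$. For such a kernel, $K\in\Oo(\alpha)$ means that
\begin{equation}\label{3.7}
\sum_y\langle y\rangle^m\|K(0,y)\|_q\le C\e^{-\kappa}\alpha\qquad\forall\, m,q,\kappa .
\end{equation}
This class is invariant under transposition, and H\"older's inequality gives
$\Oo(\alpha)\Oo(\alpha')\subset\Oo(\alpha\alpha')$. If $K\in\Oo(\alpha)$ and a field
satisfies $\phi\prec\alpha'$, then $K\phi\prec\alpha\alpha'$. These bounds also
justify all rearrangements of sums below.

For a kernel depending on an edge $e$, we write $K\in\Oo_e(\alpha)$ if
\[
\sum_{x,y}\langle x-e\rangle^m\langle y-e\rangle^m\|K(x,y)\|_q\le C\e^{-\kappa}\alpha
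\qquad\forall\, m,q,\kappa .
\]
Here the sum is over both variables. We call $K$ \textit{stable} if $K\in\Oo(1)$ and
$D_eK\in\Oo_e(1)$. A stationary field is stable if multiplication by it is.
Since $D_e(KK')=(D_eK)K'^++K^-D_eK'$, finite sums and products of stable kernels
are stable, and a stable kernel maps stable fields to stable fields.

Bounded functions of a fixed finite set of edges, such as $f$ and $\pi_\la$, are stable.
The set $S_e=\Cl^+\setminus\Cl^-$ is either empty or a finite cluster of $a^-$
containing an end of $e$. By (\ref{3.1}),
\begin{equation}\label{3.8}
\PP(x\in S_e)\le Ce^{-c|x-e|},
\end{equation}
and therefore the field $\one$ is stable.

\textbf{3.3. Estimates for the heat kernel.} Let $e^1,\dots,e^d$ be the canonical
basis. We put $\nabla_iu(x)=u(x+e^i)-u(x)$ if both $x$ and $x+e^i$ belong to $\Cl$,
whether or not the edge between them is open, and $\nabla_iu(x)=0$ otherwise.
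Then $A=\nabla^*a\nabla$ and $B=\mathsf b\,a\nabla$, where $\mathsf b$ is a
deterministic kernel of range one with entries $O(|\la|)$.

\begin{lemma}\label{L3.1}
Uniformly in $0\le t\le T$,
\[
P_t\in\Oo(1),\qquad \nabla P_t\in\Oo((1+t)^{-1/2}),\qquad
\nabla P_t\nabla^*,\ AP_t\in\Oo((1+t)^{-1}).
\]
\end{lemma}
\doc Fix $\kappa>0$. By (\ref{3.5}), the sites with $|y|>\e^{-\kappa}\sqrt{1+t}$ give
a negligible contribution to (\ref{3.7}). If $t\le\e^{-4\kappa}$, at most
$C\e^{-3d\kappa}$ sites remain, and we use $p_t\le1$. If $t>\e^{-4\kappa}$, the
remaining sites satisfy $|y|\le t-1$, and $\PP(\mathcal T_y>t)$ is negligible.
So we may use (\ref{3.4}), together with $\bar p_t\le Ct^{-d/2}$ and
$|\bar p_t(x+e^i)-\bar p_t(x)|\le Ct^{-(d+1)/2}$, and sum over
$C\e^{-d\kappa}t^{d/2}$ sites. In both cases the first two claims follow with a loss
$\e^{-C(d,m)\kappa}$, which is admissible since $\kappa$ is arbitrary. The other
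claims follow from
$\nabla P_t\nabla^*=(\nabla P_{t/2})(\nabla P_{t/2})^*$ and
$AP_t=(\nabla P_{t/2})^*a(\nabla P_{t/2})$. \hfill$\Box$

\medskip
We introduce the operators
\[
R=\int_0^TP_t\,dt,\qquad H=P_T+BR .
\]
Since $AR=\one-P_T$, we have
\begin{equation}\label{3.9}
(A-B)R=\one-H,\qquad H1=\one,\qquad BR\in\Oo(\mu),
\end{equation}
the last relation by Lemma \ref{L3.1}.

\begin{lemma}\label{L3.2}
The kernel $H$ is stable.
\end{lemma}
\doc Let $e=\{z,z'\}$ and $\partial_eu=u(z')-u(z)$. Opening $e$ adds
$\partial_e^*\partial_e$ to the Laplacian of the open graph. Duhamel's formula
on $\Cl^+$ gives
\begin{equation}\label{3.10}
P_t^+-P_t^-=1_{S_e}P_t^+-\int_0^t(P^-_{t-t'}\partial_e^*)(\partial_eP^+_{t'})\,dt' .
\end{equation}
The first term belongs to $\Oo_e(1)$ by (\ref{3.8}). The integrand has rank one, so
it suffices to estimate its two factors. We say that a random function $u$ has size
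$\alpha$ if $\sum_x\langle x-e\rangle^m\|u(x)\|_q\le C\e^{-\kappa}\alpha$ for all
$m,q,\kappa$. The integrand vanishes if neither end of $e$ lies in $\Cl^-$. Two
events remain, and we multiply by their indicators.

(a) Both ends lie in $\Cl^-$. Then $\partial_e$ is, up to sign, an entry of both
$\nabla^-$ and $\nabla^+$. By Lemma \ref{L3.1}, the functions
\begin{equation}\label{3.11}
P_t^-\partial_e^*,\qquad B^-P_t^-\partial_e^*,\qquad \partial_eP_t^+
\end{equation}
have sizes $(1+t)^{-1/2}$, $|\la|(1+t)^{-1}$ and $(1+t)^{-1/2}$.

(b) One end, say $z$, lies in $\Cl^-$, and $z'\in S_e$. Now
$P_t^-\partial_e^*=-p_t^-(\cdot,z)$ is not a gradient. This loss is compensated by
the other factor. Since $e$ is the only open edge leaving $S_e$,
\[
\partial_eu=\sum_{x\in S_e}A^+u(x).
\]
By Lemma \ref{L3.1} and (\ref{3.8}), the functions (\ref{3.11}) have sizes
$1$, $|\la|(1+t)^{-1/2}$ and $(1+t)^{-1}$.

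In both cases the product of the first and third sizes has an integral at most
$C\ln T$ in (\ref{3.10}). Hence $D_eP_T\in\Oo_e(1)$. Next, $B^-1_{S_e}=0$, so that
\[
D_e(BR)=(B^+-B^-)R^+
-\int_0^T\!\!\int_0^t(B^-P^-_{t-t'}\partial_e^*)(\partial_eP^+_{t'})\,dt'dt .
\]
The difference $a^+\nabla^+-a^-\nabla^-$ is the restriction of $a^+\nabla^+$ to $e$
and the edges of $S_e$. Therefore the first term belongs to $\Oo_e(|\la|T^{1/2})$.
In both cases (a) and (b), the double integral belongs to
$\Oo_e(|\la|T^{1/2}\ln T)$. It remains to note that $|\la|T^{1/2}=\mu\le1$.
\hfill$\Box$

\section{Smoothing operators}

\textbf{4.1.} Let $\Delta u(x)=\sum_{|y-x|=1}(u(y)-u(x))$. We use the smoothing operator
\[
\Theta=\exp(\bar\sigma^2T\Delta/4).
\]
It is the convolution with an even probability density
$\Theta(x)\le C\e^d\rho(x)$. The operator $\Theta^2$ has the symbol
$\exp(-\bar\sigma^2T\sum_i(1-\cos k_i))$. Its kernel $\Theta_2$ has covariance
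$\bar\sigma^2TI$, and $|\Theta_2-\bar p_T|\le C\e^{d+1}$ by the classical local
limit theorem. Arguing as in Lemma \ref{L3.1}, we obtain from (\ref{3.4}) that
\begin{equation}\label{4.1}
P_T-\theta^{-1}\one\Theta^2\one\in\Oo(\e).
\end{equation}

We denote by $|\cdot|_2$ the norm in $\ell^2(\Z^d)$.

\begin{lemma}\label{L4.1}
If $\phi$ is a stable field and $w\in\ell^1(\Z^d)$ is deterministic, then
\[
\sum_xw(x)(\phi(x)-\E\phi)\prec|w|_2 .
\]
\end{lemma}
\doc The $D_e$-difference of the sum has norm at most
$\sum_x|w(x)|\,\|D_e\phi(x)\|_q$. For each of the $d$ directions of $e$, this is the
convolution of $|w|$ with a sequence whose $\ell^1$-norm is at most
$C\e^{-\kappa}$. Apply Young's inequality and (\ref{3.6}). \hfill$\Box$

\medskip
\textbf{4.2.} To average functions over the cluster, we set
\[
\Pi=\nu\,\Theta\one,\qquad \nu=1/\max(\varrho,\theta/2),\qquad
\varrho(x)=\sum_{y\in\Cl}\Theta(x-y).
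\]
By Lemma \ref{L4.1}, $\varrho-\theta\prec\e^{d/2}\le\e$. In particular, the event
$\varrho(0)<\theta/2$ has negligible probability. In view of (\ref{4.1}),
\begin{equation}\label{4.2}
\Pi-\theta^{-1}\Theta\one\in\Oo(\e),\qquad P_T-\one\Theta\Pi\in\Oo(\e),\qquad
\Pi1-1\ \mbox{ is negligible}.
\end{equation}
The field $\nu$ is a bounded Lipschitz function of $\varrho$. Hence
$D_e\nu(x)\prec\e^d\rho(x-e)$ by (\ref{3.8}), and both $\nu$ and $\Pi$ are stable.

\begin{lemma}\label{L4.2}
Let $K$ be a stable kernel, $\phi$ a stable field, and $M=\Pi K\Theta$. Then
\[
M(x,y)\prec\e^d\rho(x-y),\qquad M-\E M\in\Oo(\e^{d/2}),\qquad
\Pi\phi-\E\Pi\phi\prec\e^{d/2}.
\]
\end{lemma}
\doc The first bound follows from $\Pi K\in\Oo(1)$ and $\Theta\le C\e^d\rho$.
With the stable kernel $K'=\one K$ we have
$D_eM=(D_e\nu)\Theta K'^+\Theta+\nu^-\Theta(D_eK')\Theta$, and there is a similar
formula for $D_e\Pi\phi$. Consequently,
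\[
D_eM(x,y)\prec\e^{2d}\rho(x-e)\rho(y-e),\qquad D_e\Pi\phi(x)\prec\e^d\rho(x-e).
\]
Now (\ref{3.6}) gives the third bound, and also
$(M-\E M)(x,y)\prec\e^{3d/2}\rho(x-y)$. Summation over $y$ gives the second one.
\hfill$\Box$

\section{Expansion of the velocity}

\textbf{5.1. Preliminaries.} The law $\PP$ is not invariant for the environment seen
from the biased walk. The next lemma shows that a field which is small under $\PP$
is nevertheless small along the trajectory.

\begin{lemma}\label{L5.1}
Let $\la$ be real, $\e^2\le|\la|\le\e$. Let $r\prec\e^d$ be a stationary field such
that, for some fixed $m_0\ge1$,
\begin{equation}\label{5.1}
\|D_er(0)\|_q\le C\e^{-m_0}(1+\e^{m_0}|e|)^{-m}\qquad\forall\, m,q .
\end{equation}
Then, for every $\delta>0$ and all small $\e$,
\[
\sup_{n\ge1}\ \frac1n\,\bE_\la\sum_{k<n}|r(X_k)|\le C\e^{d-\delta}.
\]
\end{lemma}

The proof is given in Section 6.

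\textbf{5.2. The ansatz.} Fix $\delta\in(0,1/4)$ and an integer $N\ge d/\delta$.
From now on $\mu\le\e^\delta$. We put
\begin{equation}\label{5.2}
K=H-\one\Theta\Pi,\qquad J=\sum_{j=0}^{N-1}K^j\one,\qquad M=\Pi J\Theta,\qquad
\bar M=\E M,\qquad V=M-\bar M .
\end{equation}
All these kernels are stable. The operator $J\Theta$ smooths a function and adds
the correctors to it. The convolution operator $1-\bar M$ plays the role of the
$\e$-dependent homogenized operator. By (\ref{3.9}), (\ref{4.2}) and Lemma \ref{L4.2},
\begin{equation}\label{5.3}
K\in\Oo(\e+\mu),\qquad \Pi J-\theta^{-1}\Theta\one\in\Oo(\e+\mu),\qquad
V\in\Oo(\e^{d/2}).
\end{equation}
The field $K1=\one\Theta(1-\Pi1)$ is negligible. Hence so are $M1-1$, $\bar M1-1$
and $V1$.

Let $\ell(x)=\e\zeta\cdot x$, where $|\zeta|\le1$. Since $H1=\one$, the function
\[
b_0(x)=(H-\one)\ell(x)=\sum_yH(x,y)\ell(y-x)
\]
is a stationary field, and it is stable by Lemma \ref{L3.2}. We define
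\begin{equation}\label{5.4}
\gamma=\gamma_\e(\la)=\frac{\E\,\Pi J(b_0+\pi_\la f)}{\E\,\Pi J\pi_\la},\qquad
b=b_0+\one\pi_\la(f-\gamma),\qquad s=\Pi Jb .
\end{equation}
The numerator and the denominator of $\gamma$ are polynomials in $e^{\pm\la_i}$.
By (\ref{5.3}), the denominator is $\bar\pi+o(1)$. Therefore
\begin{equation}\label{5.5}
\gamma_\e\ \mbox{ is holomorphic and }\ \gamma_\e\prec1\
\mbox{ in the complex ball }\ |\la|\le\e^{1+\delta}.
\end{equation}
The fields $b$ and $s$ are stable. The choice of $\gamma$ gives $\E s=0$, so that
$s\prec\e^{d/2}$ by Lemma \ref{L4.2}.

\begin{lemma}\label{L5.2}
Let $\la$ be real, $|\la|\le\e^{1+\delta}$, and let $\gamma$ be given by
(\ref{5.4}). Then (\ref{2.3}) holds with stationary fields $\psi$ and $r$ such that
$\psi$ has moments of all orders, $r\prec\e^d$, and (\ref{5.1}) is satisfied.
\end{lemma}
\doc We proceed in four steps.

1$^\circ$ \textit{The homogenized equation.} By (\ref{5.3}), $\bar M=\Theta^2+Y$,
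where $Y\in\Oo(\e^\delta)$ is a real convolution kernel with negligible sum.
We denote symbols by a hat, with $k\in[-\pi,\pi]^d$. Up to a negligible term,
\[
|{\rm Re}\,\hat Y(k)|\le\sum_y|Y(y)|(1-\cos k\cdot y)
\le C\e^{\delta/2}\min(1,|k|^2/\e^2).
\]
The symbol of $1-\Theta^2$ is at least $c\min(1,|k|^2/\e^2)$. Put $\eta=\e^d$.
For small $\e$, the operator $G=(1+\eta-\bar M)^{-1}$ is thus well defined, and
\begin{equation}\label{5.6}
|\hat G(k)|\le\frac{C}{\eta+\min(1,|k|^2/\e^2)} .
\end{equation}
The derivatives of order $m$ of $\hat G$ are $O(\e^{-d-(d+2)m})$, whence
\begin{equation}\label{5.7}
|G(x)|\le C\e^{-d}(1+\e^{d+2}|x|)^{-m}\qquad\forall\, m .
\end{equation}
The stationary field $\Psi=Gs$ solves the equation
\begin{equation}\label{5.8}
(1+\eta-\bar M)\Psi=s .
\end{equation}

2$^\circ$ \textit{Estimates for $\Psi$.} We have $(1+\eta)\Psi=s+G's$, where
$G'=G\bar M$. The symbol of $\bar M$ is bounded, and $|\bar M|_2\prec\e^{d/2}$ by
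Lemma \ref{L4.2}. We use Plancherel's identity and (\ref{5.6}), treating the regions
$|k|\le\e$ and $|k|>\e$ separately. Since $d\ge2$, this gives
\[
|G'|_2^2\le C\e^d\int_{|k|\le1}\frac{dk}{(\eta+|k|^2)^2}+C|\bar M|_2^2\prec1,
\]
\[
|G'(\cdot+y)-G'|_2^2\le C\e^{d+2}|y|^2\int_{|k|\le1}\frac{|k|^2\,dk}{(\eta+|k|^2)^2}
+C|\bar M|_2^2\prec\e^d\langle y\rangle^2 .
\]
For $d=2$ the last integral is of order $|\ln\e|$, which the symbol $\prec$ absorbs.
By Lemma \ref{L4.1} and the bound $s\prec\e^{d/2}$,
\begin{equation}\label{5.9}
\Psi\prec1,\qquad \Psi(y)-\Psi(0)\prec\e^{d/2}\langle y\rangle .
\end{equation}
Combining (\ref{5.3}) and (\ref{5.9}), we obtain the key estimate
\begin{equation}\label{5.10}
V\Psi(0)=\sum_yV(0,y)(\Psi(y)-\Psi(0))+\Psi(0)\,V1(0)\prec\e^{d/2}\cdot\e^{d/2}=\e^d .
\end{equation}

3$^\circ$ \textit{The discrepancy.} We set
\[
u=\ell+J(b+\Theta\Psi),\qquad U=\e Ru .
\]
Since $\e^2R1=\one$, we have $U(x)=\zeta\cdot x+\psi(x)$ on $\Cl$, where $\psi$ is
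stationary and has moments of all orders. By (\ref{5.2}),
\[
(\one-H)J=\one-K^N-\one\Theta\Pi J .
\]
Therefore, on $\Cl$,
\[
(\one-H)u=-b_0+b+\Theta(\Psi-M\Psi-s)-K^N(b+\Theta\Psi).
\]
By (\ref{5.8}), $\Psi-M\Psi-s=-\eta\Psi-V\Psi$. Hence
$(\one-H)u=\pi_\la(f-\gamma)-r$ on $\Cl$, where
\[
r=\one\Theta(\eta\Psi+V\Psi)+K^N(b+\Theta\Psi).
\]
In view of (\ref{3.9}), this is (\ref{2.3}). The bound $r\prec\e^d$ follows from
(\ref{5.9}), (\ref{5.10}) and $K^N\in\Oo(\e^{N\delta})$.

4$^\circ$ \textit{Dependence on distant edges.} Replace $\e$ by $\e^{d+2}$ in the
definition of stability. All stable kernels and fields remain stable in this
weaker sense. By (\ref{5.7}), the kernel $\e^{d(d+3)}G$ becomes stable as well.
Then so does the field $\e^{d(d+3)}r$, and (\ref{5.1}) follows with
$m_0=d(d+3)+1$. \hfill$\Box$

\medskip
\textbf{5.3. Proof of Theorems \ref{th1} and \ref{th2}.}

1$^\circ$ Let $\la$ be real, $\e^2\le|\la|\le\e^{1+\delta}$. By (\ref{2.3}), for a
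fixed configuration the sequence
\[
U(X_n)-U(0)-\e\sum_{k<n}\Big(\gamma-f+\frac r{\pi_\la}\Big)(X_k)
\]
is a martingale. Its first $n$ increments are bounded by $C(1+\psi_n^*)$, where
$\psi_n^*=\max_{|x|\le n}|\psi(x)|$. For fixed $\e$ we have
$\|\psi_n^*\|_{4d}=O(n^{1/4})$. So both the martingale and $\psi(X_n)$ are $o(n)$ in
$L^2(\bP_\la)$. Since $\pi_\la\ge c$ on $\Cl$, Lemmas \ref{L5.1} and \ref{L5.2} yield
\begin{equation}\label{5.11}
\limsup_{n\to\infty}\bE_\la\Big|\frac{\zeta\cdot X_n}n+\frac\e n\sum_{k<n}f(X_k)
-\e\gamma_\e(\la)\Big|\le C\e^{d+1-\delta}.
\end{equation}

2$^\circ$ We now remove the dependence on $\e$. Take $f=0$ and $|\zeta|=1$.
For a large integer $j$, define $\e$ by $\e^{1+2\delta}=2^{-j}$. By (\ref{5.5}) and
Cauchy's inequalities, in the ball $|\la|\le2^{-j}$ the function $\gamma_\e$ differs
by at most $C\e^d$ from its Taylor polynomial of degree $2N$. Hence (\ref{5.11})
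provides polynomials $\mathcal P_j$ of degree at most $2N$ such that
\[
|\zeta\cdot v(\la)-\mathcal P_j(\la)|\le C2^{-j\beta}\quad
\mbox{for }\ 2^{-j-2}\le|\la|\le2^{-j},\qquad \beta=\frac{d+1-\delta}{1+2\delta}.
\]
We take $\delta$ so small that $d<\beta<d+1$. On the annulus
$2^{-j-2}\le|\la|\le2^{-j-1}$ we have
$|\mathcal P_j-\mathcal P_{j+1}|\le C2^{-j\beta}$. All norms on polynomials of degree
at most $2N$ are equivalent. So, by scaling, the coefficients of degree $m$ of
$\mathcal P_j-\mathcal P_{j+1}$ are $O(2^{-j(\beta-m)})$.

For $m\le d$ the coefficients of $\mathcal P_j$ therefore converge, at the rate
$2^{-j(\beta-m)}$. For $m\ge d+1$ they are $O(2^{j(m-\beta)})$. The limits of the
former define a polynomial of degree at most $d$ which approximates
$\zeta\cdot v(\la)$ with error $O(|\la|^\beta)$. Such a polynomial is unique, so it
does not depend on $\delta$. Since $\beta\to d+1$ as $\delta\to0$, we obtain
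(\ref{2.1}). The map $v$ commutes with the symmetries of the lattice. Hence $\V$ is
odd, and its linear part is a multiple of the identity.

For Theorem \ref{th2}, take $\zeta=0$ and divide (\ref{5.11}) by $\e$. The expression
$\limsup_n\bE_\la|\cdot|$ obeys the triangle inequality, so the same argument
applies with $\beta=(d-\delta)/(1+2\delta)\in(d-1,d)$.

3$^\circ$ It remains to identify the linear part of $\V$. Take $f=0$, $|\zeta|=1$ and
$\la=\e^{1+2\delta}\zeta$, so that $\mu=\e^{2\delta}$. Introduce the stationary fields
\[
\mathsf m_j(t,x)=\sum_yp_t(x,y)(\zeta\cdot(y-x))^j,\qquad j=1,2 .
\]
We use (\ref{4.1}), and then Lemma \ref{L4.1} with $\phi=\one$ and
$w=\Theta_2\ell^j$. The result is
\begin{equation}\label{5.12}
\e\,\mathsf m_1(T,0)\prec\e,\qquad
\e^2\mathsf m_2(T,0)-\bar\sigma^2\one(0)\prec\e .
\end{equation}
Now $b_0=\e\,\mathsf m_1(T,\cdot)+BR\ell$, where $BR\ell\prec\mu$. By (\ref{5.3}) and
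(\ref{5.4}),
\begin{equation}\label{5.13}
\gamma=(\theta\bar\pi)^{-1}\E\,BR\ell(0)+o(\mu).
\end{equation}
On the event $0\in\Cl$, the backward heat equation gives
\[
\partial_t\mathsf m_2(t,0)=\sum_xa_{0x}\big[\mathsf m_2(t,x)-\mathsf m_2(t,0)
+2(\zeta\cdot x)\mathsf m_1(t,x)+(\zeta\cdot x)^2\big].
\]
We take the expectation and exchange the ends of the edge by stationarity.
The terms with $\mathsf m_2$ cancel, and $2\mathsf m_1(t,x)$ may be replaced by
$\mathsf m_1(t,x)-\mathsf m_1(t,0)$. Thus
\[
\e\,\partial_t\E\,\mathsf m_2(t,0)
=\E\sum_xa_{0x}(\zeta\cdot x)\big(P_t\ell(x)-P_t\ell(0)\big).
\]
Integrate over $0\le t\le T$ and use $e^{\la\cdot x}-1=|\la|\zeta\cdot x+O(|\la|^2)$.
By Lemma \ref{L3.1} and (\ref{5.12}),
\[
\E\,BR\ell(0)=\e|\la|\,\E\,\mathsf m_2(T,0)+o(\mu)=\theta\bar\sigma^2\mu+o(\mu).
\]
By (\ref{5.13}) and (\ref{3.3}), $\e\gamma=\sigma^2|\la|+o(|\la|)$. Together with
(\ref{5.11}), this shows that the linear part of $\V$ is $\sigma^2\la$.
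\hfill$\Box$

\section{Time spent in atypical regions}

In this section we prove Lemma \ref{L5.1}. The idea is that no lattice path can meet
many sites of a rare kind, while each site is visited only polynomially many
times in $1/|\la|$, on average. Here and in Section 7, $\la=h\omega$ is real, with
$h>0$ and $|\omega|=1$.

\textbf{6.1.} For a stationary field $\phi\ge0$ put
\[
\Nn(\phi)=\sup_{n\ge1}\frac1n\,\E\max_\Gamma\sum_{x\in\Gamma}\phi(x).
\]
Here $\Gamma=\{x_0,\dots,x_{n-1}\}$ runs over the ranges of nearest-neighbour paths
in $\Z^d$ with $x_0=0$, and each site is counted once. The functional $\Nn$ is
monotone, homogeneous and countably subadditive. The following is a version of the
bound for greedy lattice animals \cite{CGGK}, \cite{Ma}.

\begin{lemma}\label{L6.1}
If $\phi(0)$ depends only on the edges in $Q_l(0)$, $l\ge1$, then
$\Nn(\phi)\le Cl^d\|\phi\|_{2d}$.
\end{lemma}
\doc First let $\phi$ be the indicator of an event of probability $\alpha>0$.
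Restrict the sum to one residue class modulo $2l+1$, so that its terms are
independent, and let $Z$ be the resulting maximum. We claim that
$\E Z\le Cn\alpha^{1/d}$.

Put $k=\lceil\alpha^{-1/d}\rceil$. If $n<k$, then
$\E Z\le(2n)^d\alpha\le Cn\alpha^{1/d}$. If $n\ge k$, let $m=\lceil n/k\rceil$ and
round the points $x_0,x_k,x_{2k},\dots$ to the grid $k\Z^d$. We see that $\Gamma$ is
contained in one of at most $C^m$ deterministic sets, each having at most $m(5k)^d$
sites. Hence $\E e^Z\le C^m\exp(2\alpha m(5k)^d)\le e^{Cm}$, and the claim follows
from Jensen's inequality.

Summing over the classes, we get $\Nn(\phi)\le Cl^d\alpha^{1/d}$. For general $\phi$
this gives
$\Nn(\phi)\le Cl^d\int_0^\infty\PP(\phi>t)^{1/d}dt\le Cl^d\|\phi\|_{2d}$.
\hfill$\Box$

\medskip
\textbf{6.2.} The chain (\ref{1.1}) is reversible, with conductances
$c_{xy}=a_{xy}e^{\la\cdot(x+y)}$ and weights $c(x)=e^{2\la\cdot x}\pi_\la(x)$.
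For $x\in\Cl$, let $g(x,y)$ be the expected number of visits to $y$ of the walk
started at $x$, in a fixed configuration. Put $g(x)=g(x,x)$ on $\Cl$ and $g(x)=0$
elsewhere. This is a stationary field.

\begin{lemma}\label{L6.2}
For small $h$, uniformly in $\omega$, we have $\Nn(g^2)\le Ch^{-2d-2}$.
\end{lemma}
\doc Let $0\in\Cl$. The ratio $g(0)/c(0)$ is the effective resistance between $0$ and
infinity \cite[Ch.~2]{LP}. By Rayleigh's monotonicity principle,
\begin{equation}\label{6.1}
g(0)\le C\sum_{y\in\Gamma}e^{-2\la\cdot y}
\end{equation}
for any infinite self-avoiding open path $\Gamma$ starting at $0$.

For $l\ge4d$, put $z_l=\lfloor2dl\omega\rfloor$, with the integer part taken in each
coordinate. Let $E_l$ be the event that the three n cubes $Q_l(z_l)$,
$Q_{\lfloor l/2\rfloor}(z_l)$ and $Q_{4dl}(0)$ are good. It depends only on the edges
in the last cube, and $\PP(E_l^c)\le Ce^{-cl}$ by (\ref{3.2}). Let $L\ge4d$ be the
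least integer such that $E_l$ holds for all $l\ge L$.

For $l\ge L$, the large components of $Q_l(z_l)$ and $Q_{l+1}(z_{l+1})$ both contain
that of $Q_{\lfloor l/2\rfloor}(z_l)$. The large component of $Q_{4dL}(0)$ contains
the origin and the large component of $Q_L(z_L)$. So $\Gamma$ can be chosen in
$Q_{4dL}(0)\cup\bigcup_{l\ge L}Q_l(z_l)$. Since $\omega\cdot y\ge l$ on $Q_l(z_l)$,
estimate (\ref{6.1}) gives $g(0)\le CL^de^{ChL}+Ch^{-d-1}$.
Either $L=4d$ or $E_{L-1}$ fails. Consequently,
\[
g(0)^2\le Ch^{-2d-2}+C\sum_{l\ge4d}l^{2d}e^{Chl}1_{E_l^c}.
\]
By Lemma \ref{L6.1}, the value of $\Nn$ on the last sum is at most
$C\sum_ll^{3d}e^{Chl-cl/(2d)}$. This is bounded for small $h$. \hfill$\Box$

\medskip
\textbf{6.3. Proof of Lemma \ref{L5.1}.} Put $\phi=(|r|-\e^{d-\delta})_+$ and
$\chi=\phi^2$. Since $r\prec\e^d$, Markov's inequality shows that $\phi$ and $\chi$
are negligible. By H\"older's inequality, $\chi$ satisfies (\ref{5.1}).

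Let $\chi_l$ be the conditional expectation of $\chi$ given the edges in $Q_l(0)$,
and let $l_0=\lceil\e^{-2m_0}\rceil$. Revealing the other edges one at a time, we find
\[
\|\chi-\chi_l\|_{2d}\le\sum_{e\not\subset Q_l(0)}\|D_e\chi\|_{2d}\le Cl^{-m}
\qquad\mbox{for } l\ge l_0\mbox{ and every }m .
\]
We apply Lemma \ref{L6.1} to each term on the right-hand side of
\[
\chi\le\chi_{l_0}+\sum_{j\ge0}|\chi_{2^{j+1}l_0}-\chi_{2^jl_0}|
\]
and conclude that $\Nn(\phi^2)$ is negligible.

Now use the strong Markov property at the first visit to each site, and then the
Cauchy--Schwarz inequality:
\[
\bE_\la\sum_{k<n}\phi(X_k)\le\bE_\la\sum_{x\in\{X_0,\dots,X_{n-1}\}}\phi(x)g(x)
\le\frac n\theta\,\Nn(\phi^2)^{1/2}\Nn(g^2)^{1/2}.
\]
By Lemma \ref{L6.2} and the assumption $h\ge\e^2$, the coefficient of $n$ is
negligible. Since $|r|\le\e^{d-\delta}+\phi$, the lemma follows. \hfill$\Box$

\section{Monotonicity of the speed}

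We shall bound the higher derivatives of $v(h\omega)$ by negative powers of $h$ and
interpolate with (\ref{2.1}). For this purpose we follow the spectral estimate and
the regeneration structure of \cite{Sz}, keeping track of the dependence on $h$.

By symmetry we may assume that $\omega_1=\max_i|\omega_i|$. We call $\omega\cdot x$
the \textit{level} of $x$. We fix $\kappa\in(0,1/10)$ and $q\ge10$, and take $h$
small in terms of these numbers. All estimates are uniform in $\omega$.

\textbf{7.1. Progress of the walk.} Let $\Omega_n$ be the event that
\[
\omega\cdot(X_k-X_j)\ge hn^{-\kappa}(k-j)-h^{-1}n^\kappa\qquad
\mbox{for all }0\le j\le k\le n .
\]

\begin{lemma}\label{L7.1}
For $n\ge1/h$ we have $\bP_\la(\Omega_n^c)\le Cn^{-q}$.
\end{lemma}
\doc Take $l=\lceil C_1\ln n\rceil$ with $C_1=C_1(q)$ large. By (\ref{3.2}), outside
an event of probability $Cn^{-q}$, all the cubes $Q_l(z)$ and
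$Q_{\lfloor l/2\rfloor}(z)$ with $z\in Q_{10dn}(0)$ are good. Fix such a configuration.

Let $x\in\Cl\cap Q_n(0)$. As in Lemma \ref{L6.2}, the large components of the cubes
$Q_l(x+\lfloor i\omega\rfloor)$, $0\le i\le4dn$, form a connected set containing $x$.
So these cubes contain a self-avoiding open path $\Gamma_x$ from $x$ to the
complement of $Q_n(0)$. Summing over $i$, we get
\[
\sum_{e\in\Gamma_x}e^{-\la\cdot(e-x)}\le\Lambda,\qquad
\sum_{x:\,e\in\Gamma_x}e^{-\la\cdot(e-x)}\le\Lambda,\qquad
\Lambda=Cl^de^{Chl}h^{-1}.
\]
If $u$ is real and supported in $\Cl\cap Q_n(0)$, the first bound and the
Cauchy--Schwarz inequality give
$u(x)^2\le\Lambda\sum_{e\in\Gamma_x}e^{\la\cdot(e-x)}(\partial_eu)^2$.
Multiplying by $c(x)$ and using the second bound, we obtain for small $h$
\[
\sum_xc(x)u(x)^2\le C\Lambda^2\sum_ec_e(\partial_eu)^2
\le h^{-2}n^\kappa\sum_ec_e(\partial_eu)^2 .
\]

The transition operator of the walk killed outside $Q_n(0)$ is self-adjoint with
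respect to the weight $c(x)$. Its spectrum is symmetric, since the lattice is
bipartite. So its norm is at most $1-h^2n^{-\kappa}$, and the killed walk passes from
$x$ to $y$ in $m$ steps with probability at most
\[
C\exp\big(\la\cdot(y-x)-mh^2n^{-\kappa}\big).
\]
If $\omega\cdot(y-x)<hn^{-\kappa}m-h^{-1}n^\kappa$, this is at most
$C\exp(-n^\kappa)$. The walk started at $0$ stays in $Q_n(0)$ up to time $n$.
Summation over $j,k,x,y$ completes the proof. \hfill$\Box$

\medskip
In particular, $\omega\cdot X_n\to\infty$ almost surely.

\textbf{7.2. The escape probability.} Let $\tilde\bP$, with expectation $\tilde\bE$,
be the joint law of the configuration conditioned to have all $2d$ edges at $-e^1$
open, and of the walk started at $0$. Let $\mathcal D$ be the event that
$\omega\cdot X_k\ge0$ for all $k$. On a finite cluster the walk visits $-e^1$ almost
surely. Hence $\mathcal D$ implies $0\in\Cl$, and
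\begin{equation}\label{7.1}
\tilde\bP(\,\cdot\cap\mathcal D)\le C\,\bP_\la(\,\cdot\,).
\end{equation}
We claim that
\begin{equation}\label{7.2}
\alpha:=\tilde\bP(\mathcal D)\ge ch^{2+6\kappa}.
\end{equation}

For $x\in\Cl$, let $\xi(x)$ be the probability, in a fixed configuration, that the
walk started at $x$ is strictly above the level of $x$ at all positive times.
Put $\xi=0$ outside $\Cl$. Decomposing the trajectory at the last time it attains
its lowest level, and using reversibility, we get on the event $0\in\Cl$
\[
1\le\sum_{\omega\cdot x\le0}g(0,x)\xi(x)
\le C\sum_{x\in\Cl,\ \omega\cdot x\le0}e^{2\la\cdot x}g(x,0)\xi(x).
\]
We take the expectation and shift $x$ to the origin. With
$n_1=\lceil h^{-2-6\kappa}\rceil$, this yields
\[
\theta\le C\,\bE_\la\Big[\xi(0)\sum_{k\ge0}\min(1,e^{-2\la\cdot X_k})\Big]
\le Cn_1\E\xi+C\sum_{k\ge n_1}\big(e^{-k^\kappa}+k^{-q}\big),
\]
because $2\la\cdot X_k\ge k^\kappa$ on $\Omega_k$ for $k\ge n_1$. So $\E\xi\ge c/n_1$.

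No site of positive level is adjacent to $-e^1$. Opening the edges at $-e^1$
therefore affects only the first step of a trajectory counted in $\xi(0)$, and
changes its probability by a bounded factor. This proves (\ref{7.2}).

\textbf{7.3. Regeneration.} A time is a \textit{record} if the level at that time is
strictly greater than all earlier levels. We call $n\ge2$ a \textit{ladder time} if
$n-2$ is a record, the next two steps both equal $e^1$, and all edges at $X_{n-1}$ are
open. Let $\mathcal H_n$ be generated by $X_0,\dots,X_n$ and the states of the edges
at $X_0,\dots,X_{n-1}$. Under $\tilde\bP$, given $\mathcal H_n$, the remaining edges
not incident to $-e^1$ are independent and have their original law. Since
$\omega_1=\max_i|\omega_i|$, we have two properties.

(i) If $n$ is a record, no edge at $X_n+e^1$ has been revealed. So, given
$\mathcal H_n$, the time $n+2$ is a ladder time with probability at least $c$.

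(ii) If $n$ is a ladder time, every revealed edge that touches the half-space
$\omega\cdot x\ge\omega\cdot X_n$ is incident to $X_n-e^1$, and all edges at that site
are open. So, given $\mathcal H_n$, the walk $X_{n+k}-X_n$ and the edges at the sites
it visits have the same law as under $\tilde\bP$, until it first reaches a negative
level.

Let $\tau$ be the first ladder time after which the walk never goes below its level
at that time.

\begin{lemma}\label{L7.2}
For $n\ge n_*:=h^{-4-30\kappa}$ we have
$\tilde\bP(\tau>n\mid\mathcal D)\le Cn^{2-q}$.
\end{lemma}
\doc Let $t_1$ be the first ladder time. Given $t_i$, let $t_i'$ be the first later
time at which the walk is below the level of $X_{t_i}$, and let $t_{i+1}$ be the first
ladder time after $t_i'$. By (ii), $\tilde\bP(t_i'<\infty)\le(1-\alpha)^i$.

We may assume that $\Omega_m$ holds for all $m\ge n$. We may also assume that, among
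the first $2n$ records, every run of $\lceil n^\kappa\rceil$ consecutive records
contains one followed by a ladder time two steps later. The part of $\mathcal D$
excluded in this way has probability at most $Cn^{1-q}$. This follows from
Lemma \ref{L7.1} and (\ref{7.1}), and from (i) applied to every second record.

Put $n'=\lceil2h^{-2}(2n)^{2\kappa}\rceil$. Then
\[
\omega\cdot(X_k-X_j)\ge n^\kappa+1\qquad\mbox{if }j\le n,\ k\ge j+n' .
\]
Indeed, we use $\Omega_{2n}$ for $k\le2n$, and $\Omega_k$ with $k-j\ge k/2$ for
$k>2n$. Consequently, if $t_i\le n$ and $t_i'<\infty$, then $t_i'\le t_i+n'$.
Moreover, the running maximum of the level grows by at least $n^\kappa+1$ on every
interval $(j,j+n']$ with $j\le n$. So the interval $(j,j+n'+2]$ contains a ladder time.

Each unsuccessful attempt before time $n$ thus takes at most $3n'$ steps. Hence
$\tau>n$ implies $t_i'<\infty$ for $i=\lfloor n/(3n')\rfloor$. By (\ref{7.2}), the
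latter event has probability at most
\[
\exp(-ch^{4+6\kappa}n^{1-2\kappa})\le\exp(-cn^\kappa).
\]
It remains to divide by $\alpha\ge c/n$. \hfill$\Box$

\medskip
\textbf{7.4. Proof of Theorem \ref{th3}.} Let $I_n\in\mathcal H_n$ be the event that
$n$ is a ladder time, all levels up to time $n$ are nonnegative, and after each earlier
ladder time $m$ the walk goes below the level of $X_m$ before time $n$. The definition
of $I_n$ does not involve $h$. The event $\{\tau=n\}\cap\mathcal D$ means that $I_n$
occurs and the walk never goes below the level of $X_n$ afterwards. By (ii),
\[
\tilde\bP(\tau=n,\ X_n=x\mid\mathcal D)=\tilde\bP(I_n,\ X_n=x).
\]
Also by (ii), under $\tilde\bP(\,\cdot\mid\mathcal D)$ the walk restarted at $\tau$ is
an independent copy of the original one. The law of large numbers,
Lemma \ref{L7.2} and (\ref{7.1}) now give
\begin{equation}\label{7.3}
v(h\omega)=\frac{\mathsf X(h)}{\mathsf T(h)},\qquad
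\mathsf X(h)=\sum_n\tilde\bE[X_n1_{I_n}],\qquad
\mathsf T(h)=\sum_nn\,\tilde\bP(I_n)\ge1 .
\end{equation}

Fix $k\ge2$ and take $q\ge k+10$. Let $w_n(h)$ be the probability of the observed
first $n$ steps in the given configuration. Differentiating a term of (\ref{7.3})
$j\le k$ times inserts the factor $W_{j,n}=w_n^{(j)}/w_n$ under the expectation.
This factor is a linear combination of products of derivatives of $\ln w_n$ whose
orders add up to $j$. Each such derivative is $O(n)$, and $(\ln w_n)'$ is a martingale
in $n$ with bounded increments.

In particular, $|W_{j,n}|\le Cn^j$. By Lemma \ref{L7.2}, the differentiated series
converge locally uniformly in $h$, and the terms with $n>2n_*$ contribute $O(1)$.
For $n\le2n_*$, Azuma's inequality gives $|W_{j,n}|\le Cn_*^{j(1/2+\kappa)}$ outside an
event of probability $2\exp(-cn_*^{2\kappa})$. These events also contribute $O(1)$
in total. Hence
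\[
|\mathsf X^{(j)}|+|\mathsf T^{(j)}|\le Cn_*^{j(1/2+\kappa)}\,\mathsf T,\qquad j\le k .
\]
Since $\kappa$ is arbitrary, we conclude that for all $k$ and $\delta>0$
\begin{equation}\label{7.4}
|\partial_h^kv(h\omega)|\le Ch^{-(2+\delta)k},\qquad 0<h\le h_0(k,\delta).
\end{equation}

Finally, put $u(h)=v(h\omega)-\V(h\omega)$ and $\varsigma=h^{2+2\delta}$. On the
interval $[h-\varsigma,h]$ we have the standard interpolation inequality
\[
\sup|u'|\le C\varsigma^{-1}\big(\sup|u|+\varsigma^k\sup|u^{(k)}|\big).
\]
Choose $k\ge(d+1)/\delta$. Then (\ref{2.1}) and (\ref{7.4}) give
$|u'(h)|\le Ch^{d-1-3\delta}$, which proves (\ref{2.2}). Since $d\ge2$, it follows that
$\partial_hv(h\omega)\to\sigma^2\omega$ as $h\to0$, uniformly in $\omega$. So both
$\omega\cdot\partial_hv$ and $v\cdot\partial_hv$ are positive for small $h>0$.
\hfill$\Box$

\section{Some remarks}

\textbf{Remark 1.} We do not prove that the exponent $d+1$ in (\ref{2.1}) is optimal,
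although we expect it to be. For the planar lattice Lorentz gas, Leitmann and
Franosch \cite{LF} computed the velocity to first order in the density of obstacles
and found a term of order $|\la|^3\ln|\la|$. This agrees with (\ref{2.1}) for $d=2$.
The exponent in (\ref{2.2}) is probably not optimal.

\textbf{Remark 2.} Theorem \ref{th3} concerns a neighbourhood of zero bias. It does
not decide whether the speed has a single maximum in the ballistic regime. Our
constants are not uniform as $p\downarrow p_c$.

\textbf{Remark 3.} The Einstein relation alone requires only a weaker estimate of the
discrepancy: the choice $\Psi=0$ in Lemma \ref{L5.2} gives $r\prec\e^{d/2}$.
Solving the homogenized equation (\ref{5.8}) turns the discrepancy into the product
(\ref{5.10}) and doubles its order. For $d=2$, the interpolation in Section 7.4 would
fail without this gain. In \cite{P}, the analogous product arises when the
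discrepancy is tested against the error of the dual problem. A gain from order $d/2$
to order $d$ for ensemble averages of uniformly elliptic equations was obtained by
Duerinckx \cite{Du}.

\textbf{Remark 4.} Several other ingredients come from earlier work. Estimate
(\ref{3.4}) rests on the regularity theory of Armstrong and Dario \cite{AD}. The use of
inequalities like (\ref{3.6}) in homogenization goes back to Naddaf and Spencer and
to Gloria and Otto \cite{GO}; for percolation clusters see \cite{Da}. The comparison
of polynomials on consecutive scales in Section 5.3 is Campanato's argument.
Regeneration times and a change of measure were used in \cite{BGN} to differentiate
the speed of a walk among uniformly elliptic conductances.

\end{document}
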